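\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\rho}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
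\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On Landau's exponent for cusp forms over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve Landau's exponent $(2r-1)/(2r+1)$ for the partial sums of the Hecke eigenvalues of any cusp form on $\GL_2$ over any number field of degree $r\geq 2$. Over a quadratic field, $3/5$ is replaced by $29/50$, and by $4/7$ if the form is tempered.
\end{abstract}

\maketitle

\section{Introduction}

Consider an entire automorphic $L$-function of degree $d\geq 2$ over $\Qq$,
$$L(s)=\sum_{n\geq 1}\frac{a(n)}{n^s},$$
whose functional equation exchanges $s$ and $1-s$. If $a(n)\ll_\eps n^\eps$, a method of Landau \cite{Landau} (see also \cite{CN,FI}) bounds the sum of the first $X$ coefficients by $X^{\frac{d-1}{d+1}+\eps}$. The true exponent is expected to be $\frac{d-1}{2d}$, and a first step towards it is to decide whether
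\begin{equation}\label{question}
\sum_{n\leq X}a(n)\stackrel{?}{\ll}X^{\frac{d-1}{d+1}-\delta}
\end{equation}
for some $\delta>0$. To locate the difficulty, split the cutoff $n\leq X$ into pieces, each made of the frequencies $n^{it}$ with $|t|\asymp T$. Up to factors $X^\eps$, such a piece has two easy bounds:
\begin{itemize}
\item[--] The {\em direct bound} $X/T$, which is the length of the interval around $X$ where the piece is concentrated.
\item[--] The {\em dual bound} $T^{\frac{d-1}2}$, obtained by applying the functional equation and taking absolute values in the resulting exponential sum.
\end{itemize}
The two agree at $T=X^{\frac{2}{d+1}}$, and \eqref{question} asks for cancellation at that point.

Savings of this kind (after removing a main term, if there is a pole) are known when the coefficients have additional structure. One case is that of $L$-functions which factor. Friedlander and Iwaniec \cite{FI} treated products of three Dirichlet $L$-functions. Huang \cite{Huang} used the factor $\zeta(s)$ to pass the exponent $3/5$ in the Rankin--Selberg problem, and this was later lowered to $4/7$ in \cite{DLY}. Another case is that of sums which count lattice points, such as the number of ideals of bounded norm \cite{Nowak}.

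Much less is known for a general cusp form $\pi$ on $\GL_2$ over a field of degree $r$, where $d=2r$. The Burgess-type bound $L(\pi,1/2+it)\ll (1+|t|)^{3r/8+\eps}$ of Yang \cite{Yang}, which sharpens \cite{MV,Wu}, gives the exponent $1-\frac{4}{3r+8}$ for tempered $\pi$ by Perron's formula. This is below Landau's exponent only if $r\geq 7$. As far as we know, \eqref{question} was open for $2\leq r\leq 6$, in particular for Hilbert and Bianchi forms over quadratic fields.

In this note we prove \eqref{question} for every cusp form on $\GL_2$ over every number field other than $\Qq$. The following data are fixed throughout.

\begin{itemize}
\item $K$ is a number field of degree $r\geq 2$ with ring of integers $\mcO$. The letter $\mfn$ denotes a non-zero ideal of $\mcO$, and $\Nm\mfn$ is its norm.
\item $\pi$ is a unitary cuspidal automorphic representation of $\GL_{2,K}$, of arbitrary level, central character and archimedean type, and
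$$L(\pi,s)=\sum_{\mfn}\frac{\lambda_\pi(\mfn)}{\Nm\mfn^{s}}.$$
We call $\pi$ {\em tempered} if it is so at all finite places.
\item $V$ is a function in $C_c^\infty(\Rr_{>0})$.
\end{itemize}
Let $U$ be a smooth function supported in $[1/2,2]$ or in $[-2,-1/2]$, with
\begin{equation}\label{Ubound}
U^{(m)}(\tau)\ll_m 1\qquad (m\geq 0).
\end{equation}
Writing $e(y)=e^{2\pi i y}$, we put $h(y)=\int_\Rr U(\tau)e(\tau y)\,d\tau$. The pieces described above are the sums
$$\mcS(X,T)=\sum_{\mfn}\lambda_\pi(\mfn)\,V\Bigl(\frac{\Nm\mfn}{X}\Bigr)\,h\Bigl(T\log\frac{\Nm\mfn}{X}\Bigr).$$

\begin{theorem}\label{thmpiece}
For $X,T\geq 1$ and $\eps>0$ we have
\begin{equation}\label{piecebound}
\mcS(X,T)\ll (XT)^{\eps}\,X^{1/2}\,T^{\frac r3-\frac12}\Bigl(1+\frac{X}{T^{4r/3}}+\frac{T^{(2r+1)/3}}{X}\Bigr)^{1/2}.
\end{equation}
The implied constant depends only on $K,\pi,V,\eps$ and the constants in \eqref{Ubound}.
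\end{theorem}

\begin{remark}
(a) At the critical point $T=X^{\frac2{2r+1}}$ the last factor in \eqref{piecebound} is bounded, and we save $T^{\frac{2r-3}{12}}$ over the direct and dual bounds.

(b) This exponent is negative for $r=1$. We obtain nothing towards \eqref{question} for cusp forms on $\GL_{2,\Qq}$.
\end{remark}

Adding up the pieces gives our main result.

\begin{theorem}\label{thmlandau}
For every $K$ and $\pi$ as above, every $X\geq 1$ and every $\eps>0$,
\begin{equation}\label{general}
\sum_{\Nm\mfn\leq X}\lambda_\pi(\mfn)\ll_{K,\pi,\eps}X^{1-\frac{21}{16r+18}+\eps}.
\end{equation}
If $\pi$ is tempered, then
\begin{equation}\label{tempered}
\sum_{\Nm\mfn\leq X}\lambda_\pi(\mfn)\ll_{K,\pi,\eps}X^{1-\frac{3}{2r+3}+\eps}.
\end{equation}
\end{theorem}

For all $r\geq 2$, both exponents are smaller than Landau's $1-\frac{2}{2r+1}$ and than $1-\frac4{3r+8}$, although \eqref{general} does not assume the Ramanujan conjecture. The first values are
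$$
\begin{array}{c|ccc}
r&\text{Landau}&\text{any }\pi&\text{tempered }\pi\\ \hline
2&3/5&29/50&4/7\\
3&5/7&15/22&2/3\\
4&7/9&61/82&8/11
\end{array}
$$

\begin{remark}
(a) Even a Weyl-type bound $L(\pi,1/2+it)\ll(1+|t|)^{r/3+\eps}$, inserted in Perron's formula, would only give the exponent $1-\frac{3}{2r+6}$. This is worse than Landau's for $r\leq4$. The extra factor $T^{-1/2}$ in \eqref{piecebound} amounts to square-root cancellation in the integral over $t$.

(b) Suppose that $K/\Qq$ is cyclic and that the Galois conjugates of $\pi$ are distinct. Then $L(\pi,s)$ is the $L$-function of a cuspidal representation of $\GL_{2r,\Qq}$ by \cite{AC}. So in every even degree $d\geq 4$, the bound \eqref{question} holds for a class of cusp forms on $\GL_{d,\Qq}$ which are in general not induced from Hecke characters.
\end{remark}

By \cite{Blasius}, the bound \eqref{tempered} applies to holomorphic Hilbert newforms whose weights are at least $2$ and have the same parity. Elliptic curves over real quadratic fields are modular \cite{FLS}, so partial summation gives the following, where Landau's exponent is $11/10$.

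\begin{corollary}
Let $E$ be an elliptic curve over a real quadratic field, with Hasse--Weil $L$-function $\sum_\mfn a_E(\mfn)\Nm\mfn^{-s}$. Then
$$\sum_{\Nm\mfn\leq X}a_E(\mfn)\ll_{E,\eps}X^{15/14+\eps}.$$
\end{corollary}

\subsection*{Principle of the proof}
After choosing generators, $\mcS(X,T)$ is a sum over the points of a lattice in $K\otimes\Rr$ that lie close to a level set of the norm. Fourier inversion turns it into an integral of additively twisted sums against a measure of total mass $T^{(r-1)/2}$. Each twisted sum is $O(X^{1/2})$, but this is not enough.

We therefore first confine the lattice point to a box of relative size $\rho=T^{-1/3}$. This plays the role of the subdivision in Jutila's method \cite{Jutila} and of the archimedean conductor lowering of Munshi \cite{Munshi}. By stationary phase each frequency sees essentially one box, so the total mass does not increase. It remains to show that the shortened sums, which have about $X\rho^r$ terms, have square-root cancellation on average.

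These sums are values of a single automorphic form, which we prescribe in the Kirillov model as in \cite{Venkatesh,MV}. The form varies slowly along the lower triangular unipotent group. Hence the average can be thickened to an integral over a subset of $\PGL_2(K\otimes\Rr)$ of volume about $1$. The Cauchy--Schwarz inequality then removes the form, and leaves us to measure the overlaps of this set with its translates under $\SL_2(\mcO)$ (Proposition \ref{propoverlap} and \S\ref{secoverlap}).

Bounding a period by the $L^2$-mass of a thickened set is an idea of Bernstein and Reznikov \cite{BR}, and our vectors are microlocalized in the sense of \cite{NV}. Flaminio, Forni and Tanis \cite{FFT} used a similarly rescaled tube for twisted horocycle integrals on hyperbolic surfaces. This approach avoids Voronoi summation and Bessel functions, and so treats all fields and levels at once.

\section{Proof of Theorem \ref{thmlandau}}

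We assume Theorem \ref{thmpiece} in this section. From now on we write $\lambda=\lambda_\pi$, implied constants may depend on $K,\pi,V,\eps$, and the value of $\eps$ may change from line to line.

\begin{lemma}\label{eighth}
We have $\sum_{\Nm\mfn\leq X}|\lambda(\mfn)|^8\ll X^{1+\eps}$. In particular $\sum_{\Nm\mfn\leq X}|\lambda(\mfn)|\ll X^{1+\eps}$.
\end{lemma}

\begin{proof}
It suffices to show that $\sum_\mfn|\lambda(\mfn)|^8\Nm\mfn^{-\sigma}$ converges for $\sigma>1$. At a ramified prime $|\lambda(\mfp^k)|\leq 1$. At an unramified prime the Satake parameters have absolute values $\alpha_\mfp^{\pm1}$, with $1\leq\alpha_\mfp\leq \Nm\mfp^{1/9}$ by \cite{KS}. Since $|\lambda(\mfp^k)|\leq(k+1)\alpha_\mfp^k$, the Euler factor at $\mfp$ is $1+O(\alpha_\mfp^8\Nm\mfp^{-\sigma})$.

Now $\alpha_\mfp^8\ll 1+|\lambda(\mfp^4)|^2$, and $\lambda(\mfp^4)$ is the coefficient at $\mfp$ of $\mathrm{Sym}^4\pi$. This representation is an isobaric sum of unitary cuspidal representations \cite{Kim,KS}. Therefore $\sum_\mfp|\lambda(\mfp^4)|^2\Nm\mfp^{-\sigma}$ converges for $\sigma>1$, by Rankin--Selberg theory \cite{JS}.
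\end{proof}

Fix $\kappa\in C_c^\infty(\Rr)$ supported in $[-1/2,1/2]$, with $\int\kappa=1$ and $\int y^m\kappa(y)\,dy=0$ for $1\leq m<r$. Put
$$f(y)=\int_y^\infty\kappa(y')\,dy',\qquad \mcK(s)=\int_\Rr\kappa(y)e^{sy}\,dy.$$
Thus $f(y)=1$ for $y\leq-1/2$ and $f(y)=0$ for $y\geq 1/2$. The entire function $\mcK$ and its derivatives decay rapidly in vertical strips, and $\mcK(s)=1+O(|s|^r)$ near $0$. For $\Re s>0$,
\begin{equation}\label{laplace}
\int_\Rr f(Ty)e^{sy}\,dy=\frac{\mcK(s/T)}{s}.
\end{equation}
For $T\geq 1$ we define
$$A(X,T)=\sum_\mfn\lambda(\mfn)f\Bigl(T\log\frac{\Nm\mfn}X\Bigr).$$

Let $\vartheta=1$ if $\pi$ is tempered and $\vartheta=7/8$ otherwise, and set
$$T_1=X^{\frac{3}{4r}},\qquad T_2=X^{\frac{3}{2r-3+6\vartheta}}.$$
As $r\geq 2$, we have
\begin{equation}\label{order}
T_1\leq T_2\leq X^{\frac3{2r+1}}.
\end{equation}
We shall show that each of three ranges of frequencies contributes $O(X^\eps\Delta)$, where
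$$\Delta=XT_2^{-\vartheta}=X^{1/2}T_2^{\frac r3-\frac12}=X^{1-\frac{3\vartheta}{2r-3+6\vartheta}}.$$
The two values of $\vartheta$ give \eqref{tempered} and \eqref{general}.

\subsection{Frequencies above $T_2$}
The weights in $\sum_{\Nm\mfn\leq X}\lambda(\mfn)$ and in $A(X,T_2)$ differ only when $\Nm\mfn=X+O(X/T_2)$. By the divisor bound there are $O(X^{1+\eps}/T_2)$ such ideals. If $\pi$ is tempered we use $\lambda(\mfn)\ll\Nm\mfn^\eps$, and otherwise H\"older's inequality and Lemma \ref{eighth}. In both cases
\begin{equation}\label{high}
\sum_{\Nm\mfn\leq X}\lambda(\mfn)-A(X,T_2)\ll X^{1+\eps}T_2^{-\vartheta}=X^\eps\Delta.
\end{equation}

\subsection{Frequencies below $T_1$}
Here the dual bound suffices. By \eqref{laplace}, Mellin inversion and a shift of contour,
$$A(X,T_1)=L(\pi,0)+\frac1{2\pi i}\int_{(-\eps)}L(\pi,s)X^s\mcK(s/T_1)\frac{ds}s.$$
Write $s=-\eps+it$. The range $|t|\leq 1$ contributes $O(1)$. For $\pm t\geq 1$, the functional equation and Stirling's formula give
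$$L(\pi,s)=|t|^{r+2r\eps+i\beta_1}e^{-2irt\log|t|+i\beta_2t}\Bigl(c_\pm+O\Bigl(\frac1{|t|}\Bigr)\Bigr)\sum_\mfn\frac{\overline{\lambda(\mfn)}}{\Nm\mfn^{1+\eps-it}},$$
with constants $c_\pm$ and real constants $\beta_1,\beta_2$. The series converges absolutely, and we integrate it term by term.

For each $\mfn$ the phase is $-2rt\log|t|$ plus a linear function of $t$. By the second derivative test, a range $Y\leq|t|\leq 2Y$ contributes
$$\ll Y^{r-\frac12+2r\eps}(1+Y/T_1)^{-2r}.$$
The term $O(1/|t|)$, estimated trivially, satisfies the same bound. Summing over dyadic $Y$, and using $T_1^{2r/3}=X^{1/2}$ and $\frac r3-\frac12>0$, we get
\begin{equation}\label{low}
A(X,T_1)\ll X^\eps T_1^{r-\frac12}=X^{\frac12+\eps}T_1^{\frac r3-\frac12}\leq X^\eps\Delta.
\end{equation}

\subsection{Frequencies between $T_1$ and $T_2$}
The function $g(y)=f(T_2y)-f(T_1y)$ is supported in $[-1/2,1/2]$. Taking $V=1$ on $[1/2,2]$, we have
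$$A(X,T_2)-A(X,T_1)=\sum_\mfn\lambda(\mfn)V\Bigl(\frac{\Nm\mfn}X\Bigr)\int_\Rr\widehat g(t)\,e\Bigl(t\log\frac{\Nm\mfn}X\Bigr)dt,$$
where, by \eqref{laplace} and analytic continuation,
$$\widehat g(t)=\frac{\mcK(s/T_2)-\mcK(s/T_1)}{s},\qquad s=-2\pi it.$$
The properties of $\mcK$ show that for all $m\geq0$
$$t^{m+1}\widehat g^{(m)}(t)\ll_m\omega(|t|),\qquad \omega(T)=\min\bigl((T/T_1)^r,\,1,\,(T_2/T)^r\bigr).$$

We insert a smooth partition of unity in $t$, with one term supported in $|t|\leq 1$ and the others in $T/2\leq\pm t\leq 2T$ for $T=1,2,4,\dots$. The first term contributes $O(X^{1+\eps}T_1^{-r})=O(X^{1/4+\eps})$. Each of the others contributes $\omega(T)\mcS(X,T)$, for a function $U$ that satisfies \eqref{Ubound} uniformly. By Theorem \ref{thmpiece} and \eqref{order}, this is
$$\ll(XT)^\eps\,\omega(T)\,X^{1/2}T^{\frac r3-\frac12}\Bigl(1+\Bigl(\frac{T_1}T\Bigr)^{\frac{2r}3}+\Bigl(\frac T{T_2}\Bigr)^{\frac{2r+1}6}\Bigr).$$
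The last expression is $\ll X^\eps\Delta$ for $T\leq T_2$, and $\ll (XT)^\eps\Delta\,(T_2/T)^{(r+1)/3}$ for $T>T_2$. Hence
$$A(X,T_2)-A(X,T_1)\ll X^\eps\Delta.$$
Together with \eqref{high} and \eqref{low}, this proves Theorem \ref{thmlandau}.

\section{Proof of Theorem \ref{thmpiece}}

\subsection{First reductions}
Complex conjugation replaces $\pi$ by its contragredient and $U(\tau)$ by $\overline{U(-\tau)}$. So we may assume that $U$ is supported in $[1/2,2]$.

Let $K_\infty=K\otimes\Rr=\prod_{v\mid\infty}K_v$ and $d_v=[K_v:\Rr]$. For $z=(z_v)\in K_\infty$ we write, with $|\cdot|$ the usual absolute value,
$$\|z\|=\max_v|z_v|,\qquad \Nm z=\prod_v|z_v|^{d_v},\qquad\Tr z=\sum_vd_v\Re z_v.$$
Error terms in $K_\infty$ refer to $\|\cdot\|$. We identify $K_\infty$ with $\Rr^r$ by real and imaginary parts, and give it the Haar measure which is self-dual for $e(\Tr(zw))$.

Let $\mfa$ run over a fixed set of ideals representing the class group. The ideals in the class of $\mfa^{-1}$ are the $\nu\mfa^{-1}$, with $\nu\in\mfa$ non-zero and taken modulo units. Put
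$$R=(X\,\Nm\mfa)^{1/r},$$
so that $R^r\asymp X$ and $\Nm(\nu\mfa^{-1})/X=\Nm(\nu/R)$.

By Dirichlet's unit theorem there is a non-negative $\beta\in C_c^\infty(K_\infty^\times)$ such that $\sum_{\eta\in\mcO^\times}\beta(\eta w)>0$ whenever $\Nm w\in\supp V$. Then $V_0(w)=V(\Nm w)\beta(w)/\sum_\eta\beta(\eta w)$ lies in $C_c^\infty(K_\infty^\times)$, and $\sum_\eta V_0(\eta w)=V(\Nm w)$. Consequently $\mcS(X,T)=\sum_\mfa S_\mfa$, where
\begin{equation}\label{Sa}
S_\mfa=R^{r/2}\sum_{0\neq\nu\in\mfa}\frac{\lambda(\nu\mfa^{-1})}{(\Nm\nu)^{1/2}}F\Bigl(\frac\nu R\Bigr),\qquad F(w)=(\Nm w)^{1/2}V_0(w)\,h(T\log\Nm w).
\end{equation}
We fix $\mfa$ from now on.

\subsection{The Kirillov model}\label{seckirillov}
Let $G=\PGL_2(K_\infty)$ and
$$\mathbf n(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad \mathbf a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad\overline{\mathbf n}(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix}.$$
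We recall two standard facts about an archimedean component $\pi_v$ (see \cite{JL} and \cite[\S3]{JS}). The smooth vectors of its Kirillov model include $C_c^\infty(K_v^\times)$, and the norm of $L^2(K_v^\times,d^\times y)$ is invariant.

Let $W=\prod_vW_v$ with $W_v\in C_c^\infty(K_v^\times)$. Consider the smooth vector of $\pi$ whose archimedean part is $W$ and whose finite part is the new vector translated by $\mathbf a(t)$. Here $t$ is a finite idele generating $(\mfa\mathfrak d)^{-1}$, with $\mathfrak d$ the different, and the additive character is $e(\Tr(\cdot))$ at infinity. Let $\varphi_W$ be the restriction of this automorphic form to $\GL_2(K_\infty)$. After scaling by a constant independent of $W$, its Fourier expansion is
\begin{equation}\label{fourier}
\varphi_W(\mathbf n(\xi)\mathbf a(y))=\sum_{0\neq\nu\in\mfa}\frac{\lambda(\nu\mfa^{-1})}{(\Nm\nu)^{1/2}}W(\nu y)\,e(\Tr(\nu\xi)).
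\end{equation}

The finite part is fixed by a compact open subgroup independent of $W$. Hence $|\varphi_W|$ is a function on $\Gamma\backslash G$, where $\Gamma$ is the image of a fixed subgroup of finite index in $\SL_2(\mcO)$. The space $\Gamma\backslash G$ is a finite cover of a union of components of the adelic quotient at that level. Since the invariant norm on $\pi$ is unique up to a scalar,
\begin{equation}\label{norm}
\int_{\Gamma\backslash G}|\varphi_W(g)|^2\,dg\ll\int_{K_\infty^\times}|W(y)|^2\frac{dy}{\Nm y}.
\end{equation}

\begin{lemma}\label{lemlie}
There are differential operators $D_1,\dots,D_r$ of order $2$ with smooth coefficients, each acting on a single factor $K_v^\times$ and depending only on $\pi$, such that
$$\frac{\partial}{\partial u_i}\varphi_W(g\,\overline{\mathbf n}(u))=\varphi_{D_iW}(g\,\overline{\mathbf n}(u)),$$
where $u_1,\dots,u_r$ are the real coordinates of $u$.
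\end{lemma}

\begin{proof}
At a real place, the matrix units $E_{12}$ and $E_{11}$ of $\mathfrak{gl}_2$ act in the Kirillov model by $2\pi iy$ and $y\partial_y$. The element $E_{11}+E_{22}$ and the Casimir element act by scalars. Hence $E_{12}E_{21}$ acts by a quadratic polynomial in $y\partial_y$, and $E_{21}$ acts by that polynomial followed by division by $2\pi iy$.

At a complex place the complexified Lie algebra is a sum of two copies of $\mathfrak{gl}_2$. The same argument applies to each copy, with $(y,\partial_y)$ and $(\bar y,\partial_{\bar y})$ respectively.
\end{proof}

\subsection{Localization}
Set
$$\rho=T^{-1/3}.$$
Fix a non-zero real function $W_0\in C_c^\infty(K_\infty)$ which is a product over the places and is supported in $\|y\|\leq 1/2$. Let
$$W(y)=W_0\Bigl(\frac{y-1}{\rho}\Bigr).$$
The integral $k_\rho=\int W(w/z)^2\,dz/\Nm z$ does not depend on $w\in K_\infty^\times$, and $k_\rho\asymp\rho^r$. Fourier inversion gives
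$$F(w)W(w/z)=T^r\int_{K_\infty}I(\zeta,z)\,e(T\Tr(\zeta w))\,d\zeta,$$
with
$$I(\zeta,z)=\int_{K_\infty}F(w)W(w/z)\,e(-T\Tr(\zeta w))\,dw.$$
We multiply the inversion formula by $W(w/z)$, integrate over $z$, and insert the result in \eqref{Sa} with $w=\nu/R$. By \eqref{fourier},
\begin{equation}\label{integralrep}
S_\mfa=\frac{R^{r/2}T^r}{k_\rho}\iint I(\zeta,z)\,\varphi_W(\mathbf g(\zeta,z,0))\,d\zeta\,\frac{dz}{\Nm z},
\end{equation}
where
$$\mathbf g(\zeta,z,u)=\mathbf n\Bigl(\frac{T\zeta}R\Bigr)\mathbf a\Bigl(\frac1{Rz}\Bigr)\overline{\mathbf n}(u).$$
The weight $I$ is concentrated near the graph of the map
$$Z(\zeta)=\frac{(\Nm\zeta)^{1/r}}{\zeta}\qquad(\zeta\in K_\infty^\times).$$

\begin{lemma}\label{lemphase}
There are a compact set $\mcD\subset K_\infty^\times$ and a constant $C$, depending only on $V_0$, with the following properties. Put
$$E=\{(\zeta,z)\in\mcD\times\mcD:\ \|z-Z(\zeta)\|\leq C\rho\}.$$
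Then $I(\zeta,z)$ vanishes unless $z\in\mcD$, we always have $I(\zeta,z)\ll T^{-(r+1)/2}$, and for every $B>0$
$$I(\zeta,z)\ll_B T^{-B}(1+\|\zeta\|)^{-B}\qquad\text{if }(\zeta,z)\notin E.$$
\end{lemma}

\begin{proof}
By the definition of $h$, we have $I=\iint P(w,\tau)\,e(T\Phi(w,\tau))\,dw\,d\tau$, where
$$P(w,\tau)=(\Nm w)^{1/2}V_0(w)W(w/z)U(\tau),\qquad\Phi(w,\tau)=\tau\log\Nm w-\Tr(\zeta w).$$
On the support of $P$ we have $\|w/z-1\|\leq\rho/2$. Thus $z$ lies in a fixed compact subset of $K_\infty^\times$, and $z=w+O(\rho)$.

Since $d\Phi=\Tr((\tau/w-\zeta)\,dw)+\log\Nm w\,d\tau$, we have
$$|\nabla\Phi|\asymp|\Theta(w,\tau)-(\zeta,0)|,\qquad\Theta(w,\tau)=(\tau/w,\log\Nm w).$$
The map $\Theta$ is a diffeomorphism from $K_\infty^\times\times\Rr_{>0}$ onto $K_\infty^\times\times\Rr$, with inverse
$$\Theta^{-1}(\zeta,l)=\bigl(e^{l/r}Z(\zeta),\ e^{l/r}(\Nm\zeta)^{1/r}\bigr).$$

We integrate by parts with the operator $(1+T|\nabla\Phi|^2)^{-1}\bigl(1+\frac1{2\pi i}\nabla\Phi\cdot\nabla\bigr)$, which fixes $e(T\Phi)$. In the variables $T^{1/2}(w,\tau)$, all derivatives of $P$ are bounded because $\rho\geq T^{-1/2}$. The derivatives of $T\Phi$ of order at least $2$ are also bounded, uniformly in $\zeta$. In these variables the coefficients of the operator, and all their derivatives, are therefore $O((1+T^{1/2}|\nabla\Phi|)^{-1})$. After $m$ integrations we obtain
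\begin{equation}\label{ibp}
I(\zeta,z)\ll_m\iint_{\supp P}\bigl(1+T^{1/2}|\Theta(w,\tau)-(\zeta,0)|\bigr)^{-m}dw\,d\tau.
\end{equation}
Taking $\Theta$ as the new variable and $m=r+2$ gives $I\ll T^{-(r+1)/2}$.

Choose $c_0>0$ such that the closed $c_0$-neighbourhood of $\Theta(\supp V_0\times[1/2,2])$ is contained in $K_\infty^\times\times\Rr$. This neighbourhood is compact, so $\Theta^{-1}$ is Lipschitz on it. Suppose that $|\Theta(w,\tau)-(\zeta,0)|\leq c_0\rho$ at some point of $\supp P$. Then $\zeta$ lies in a fixed compact subset of $K_\infty^\times$ and $w=Z(\zeta)+O(\rho)$. Hence $(\zeta,z)\in E$ for suitable $\mcD$ and $C$. If there is no such point, then $T^{1/2}|\Theta(w,\tau)-(\zeta,0)|\gg T^{1/6}(1+\|\zeta\|)$ throughout $\supp P$, and \eqref{ibp} gives the last assertion.
\end{proof}

For $z\in\mcD$, each ideal occurs $O(1)$ times in the expansion \eqref{fourier} of $\varphi_W(\mathbf g(\zeta,z,0))$. So this value is $O(X^{1/2+\eps})$ by Lemma \ref{eighth}. Using this bound outside $E$, we deduce from \eqref{integralrep} and Lemma \ref{lemphase} that
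\begin{equation}\label{afterphase}
S_\mfa\ll X^{1/2}T^{\frac{r-1}2}\rho^{-r}J+X^{1+\eps}T^{-r},\qquad J=\iint_E|\varphi_W(\mathbf g(\zeta,z,0))|\,d\zeta\,dz.
\end{equation}

\subsection{Cauchy--Schwarz}
Let $\mcQ=[0,\rho^2]^r\subset K_\infty$. A smooth function $\phi$ of one variable satisfies $|\phi(0)|\leq\ell^{-1}\int_0^\ell|\phi|+\int_0^\ell|\phi'|$. We apply this with $\ell=\rho^2$ in each coordinate of $u$. By Lemma \ref{lemlie},
$$|\varphi_W(\mathbf g(\zeta,z,0))|\ll\rho^{-2r}\sum_{\alpha\in\{0,1\}^r}\int_{\mcQ}|\varphi_{W^\alpha}(\mathbf g(\zeta,z,u))|\,du,\qquad W^\alpha=\prod_{i=1}^r(\rho^2D_i)^{\alpha_i}\,W.$$
As the $D_i$ have order $2$, each $W^\alpha$ is $O(1)$ and is supported in $\|y-1\|\leq\rho/2$. Thus \eqref{norm} gives
\begin{equation}\label{normalpha}
\|\varphi_{W^\alpha}\|_{L^2(\Gamma\backslash G)}\ll\rho^{r/2}.
\end{equation}

The map $(\xi,y,u)\mapsto\mathbf n(\xi)\mathbf a(y)\overline{\mathbf n}(u)$ is injective into $G$, and in these coordinates we may take $dg=(\Nm y)^{-2}d\xi\,dy\,du$. In the coordinates $(\zeta,z,u)$ this becomes
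\begin{equation}\label{haar}
dg=T^r\,d\zeta\,dz\,du=\rho^{-3r}d\zeta\,dz\,du.
\end{equation}
Define
$$\Omega=\{\mathbf g(\zeta,z,u):\ (\zeta,z)\in E,\ u\in\mcQ\}\subset G,\qquad \mcM=\sum_{\gamma\in\SL_2(\mcO)}\vol(\Omega\cap\gamma^{-1}\Omega).$$
We fold the integral over $\Omega$ onto $\Gamma\backslash G$, apply the Cauchy--Schwarz inequality, and unfold:
$$\int_\Omega|\varphi_{W^\alpha}(g)|\,dg=\int_{\Gamma\backslash G}|\varphi_{W^\alpha}(g)|\sum_{\gamma\in\Gamma}\mathbf 1_\Omega(\gamma g)\,dg\leq\|\varphi_{W^\alpha}\|_{L^2(\Gamma\backslash G)}\,\mcM^{1/2}.$$
With \eqref{normalpha} and \eqref{haar}, this yields
\begin{equation}\label{aftercauchy}
J\ll\rho^{-2r}\rho^{3r}\rho^{r/2}\mcM^{1/2}=\rho^{3r/2}\mcM^{1/2}.
\end{equation}
The quantity $\mcM$ does not involve $\pi$. We estimate it in \S\ref{secoverlap}.

\begin{proposition}\label{propoverlap}
We have
$$\mcM\ll T^\eps+\frac{R^r}{T^{4r/3}}+\frac{T^{(2r+1)/3}}{R^r}.$$
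\end{proposition}

\subsection{Conclusion}
By \eqref{afterphase} and \eqref{aftercauchy},
$$S_\mfa\ll X^{1/2}T^{\frac{r-1}2}\rho^{r/2}\mcM^{1/2}+X^{1+\eps}T^{-r}=X^{1/2}T^{\frac r3-\frac12}\mcM^{1/2}+X^{1+\eps}T^{-r}.$$
The last term is at most $X^{1+\eps}T^{-\frac r3-\frac12}$, which is the contribution of the middle term in \eqref{piecebound}. We insert Proposition \ref{propoverlap}, recall that $R^r\asymp X$, and sum over $\mfa$. This proves Theorem \ref{thmpiece}.

\section{Overlaps of the translates of $\Omega$}\label{secoverlap}

In this section we prove Proposition \ref{propoverlap}. We use two elementary counts.

\begin{lemma}\label{lemcount}
{\rm(a)} For any positive reals $(Y_v)$, the number of non-zero $\alpha\in\mcO$ with $|\alpha_v|\leq Y_v$ for all $v$ is $O(\prod_vY_v^{d_v})$.

{\rm(b)} For $Y\geq 1$, a non-zero ideal of $\mcO$ has $O((\log 2Y)^r)$ generators $\alpha$ with $\|\alpha\|\leq Y$.
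\end{lemma}

\begin{proof}
(a) If the product is less than $1$ there is no such $\alpha$, because $\Nm\alpha\geq1$. Otherwise, multiplication by a suitable unit makes all the $Y_v$ comparable and $\gg 1$, and the claim is clear.

(b) Such a generator satisfies $Y^{1-r}\leq|\alpha_v|\leq Y$ for all $v$. So the ratio of two of them is a unit $\eta$ with $\bigl|\log|\eta_v|\bigr|\leq r\log Y$ for all $v$.
\end{proof}

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\mcO)$ we put
$$\tilde b=\frac RT\,b,\qquad\tilde c=\frac TR\,c,\qquad j=\tilde c\zeta+d,$$
so that $ad-\tilde b\tilde c=1$. Since $\mathbf n(\xi)\mathbf a(y)\overline{\mathbf n}(u)=\left(\begin{smallmatrix}y+\xi u&\xi\\u&1\end{smallmatrix}\right)$, the relation $\gamma\,\mathbf g(\zeta,z,u)=\mathbf g(\zeta',z',u')$ in $G$ means that $j\in K_\infty^\times$ and
\begin{equation}\label{action}
\zeta'=\frac{a\zeta+\tilde b}{j},\qquad z'=j^2z,\qquad u'=u+\frac{\tilde c}{Tzj}.
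\end{equation}

Let $\mcZ_\gamma$ be the set of $\zeta$-coordinates of the points of $\Omega\cap\gamma^{-1}\Omega$. For a given $\zeta$, the pair $(z,u)$ lies in a set of measure $O(\rho^{3r})$. So by \eqref{haar},
\begin{equation}\label{Mmeas}
\mcM\ll\sum_\gamma\meas(\mcZ_\gamma).
\end{equation}
Let $\zeta\in\mcZ_\gamma$. From \eqref{action} and the definition of $E$ we get
\begin{equation}\label{conditions}
\zeta,\zeta'\in\mcD,\qquad|j_v|\asymp1\ \text{ for all }v,\qquad j^2=\frac{Z(\zeta')}{Z(\zeta)}+O(\rho).
\end{equation}
Since $u,u'\in\mcQ$, we also have
\begin{equation}\label{csize}
\|\tilde c\|\ll T\rho^2=\rho^{-1}.
\end{equation}
Finally, the identities $d=j-\tilde c\zeta$, $a=j^{-1}+\tilde c\zeta'$ and $\tilde b=j\zeta'-a\zeta$ show that
\begin{equation}\label{entries}
|a_v|,\ |\tilde b_v|,\ |d_v^{\vphantom{1}}|\ll1+|\tilde c_v|\qquad\text{for all }v,
\end{equation}
where, in this display only, $d_v$ denotes the component at $v$ of the entry $d$. Below we consider only those $\gamma$ for which $\mcZ_\gamma$ is non-empty.

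\subsection{The case $bc\neq0$}

\begin{lemma}\label{lemtransversal}
We have $\meas(\mcZ_\gamma)\ll\prod_v(1+|\tilde c_v|)^{-2d_v}$.
\end{lemma}

\begin{proof}
Let $C_0$ be a large constant and let $\Sigma$ be the set of places with $|\tilde c_v|\geq C_0$. By \eqref{conditions}, $j$ lies in a fixed compact subset of $K_\infty^\times$. We cut this set into $O(1)$ pieces, so small that $|j_v+j^*_v|\gg1$ for all $v$ whenever $j$ and $j^*$ lie in the same piece.

Let $\zeta,\zeta^*\in\mcZ_\gamma$ agree at all places outside $\Sigma$, and suppose that the corresponding $j,j^*$ lie in the same piece. Put $\delta=\|j-j^*\|$. We have $j-j^*=\tilde c(\zeta-\zeta^*)$ and $\zeta'-(\zeta^*)'=(\zeta-\zeta^*)/(jj^*)$. Hence
$$\|\zeta-\zeta^*\|\leq\delta/C_0,\qquad\|\zeta'-(\zeta^*)'\|\ll\delta/C_0.$$
The maps $Z$ and $1/Z$ are Lipschitz on $\mcD$, so \eqref{conditions} gives
$$\delta\ll\|j^2-(j^*)^2\|\ll\delta/C_0+\rho,$$
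with constants independent of $C_0$. For $C_0$ large enough this forces $\delta\ll\rho$.

Thus, once the piece and the coordinates outside $\Sigma$ are given, each $\zeta_v$ with $v\in\Sigma$ lies in a ball of radius $O(\rho/|\tilde c_v|)$. By \eqref{csize} this radius is $O(|\tilde c_v|^{-2})$. At the other places both $\zeta_v$ and $\tilde c_v$ are bounded. The lemma now follows from Fubini's theorem.
\end{proof}

We sort the matrices by the powers of two $L_v\geq 1$ such that $L_v/2<1+|\tilde c_v|\leq L_v$. By \eqref{csize} there are $O((\log2T)^r)$ possible tuples $(L_v)$. Fix one of them and put $L=\prod_vL_v^{d_v}$. By \eqref{entries} and Lemma \ref{lemcount}(a), the number of pairs $(b,c)$ with $bc\neq0$ is
$$\ll L(T/R)^r\cdot L(R/T)^r=L^2.$$

Suppose first that $bc\neq-1$. Then $a$ divides the non-zero integer $1+bc=1+\tilde b\tilde c$, whose norm is $O(T^{2r/3})$, and $\|a\|\ll T^{1/3}$. The divisor bound and Lemma \ref{lemcount}(b) leave $O(T^\eps)$ choices for $a$, and $d$ is then determined.

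Suppose next that $bc=-1$. Then $b$ is a unit with $\|b\|\ll T^{4/3}$, so there are $O(T^\eps)$ pairs $(b,c)$. As $ad=0$, there are $O(L)$ pairs $(a,d)$ by \eqref{entries}.

Each tuple $(L_v)$ therefore accounts for $O(T^\eps L^2)$ matrices. Each of these has $\meas(\mcZ_\gamma)\ll L^{-2}$ by Lemma \ref{lemtransversal}. So the matrices with $bc\neq0$ contribute $O(T^\eps)$ to \eqref{Mmeas}.

\subsection{The case $c=0$}
Here $j=d$ is a unit, bounded at every place by \eqref{conditions}. So there are $O(1)$ choices for $d$ and $a=d^{-1}$. In particular the matrices with $b=0$ contribute $O(1)$.

Let $b\neq0$. We have $\zeta'=d^{-2}(\zeta+d\tilde b)$ and $\Nm d=1$, so \eqref{conditions} becomes
$$Z(\zeta+d\tilde b)=Z(\zeta)+O(\rho).$$
Every $\zeta_1\in K_\infty^\times$ equals $(\Nm\zeta_1)^{1/r}/Z(\zeta_1)$. Hence $\zeta+d\tilde b$ is within $O(\rho)$ of a real multiple of $\zeta$, that is,
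$$d\tilde b=s\zeta+O(\rho)\qquad\text{for some }s\in\Rr.$$
If $\|\tilde b\|$ exceeds a large multiple of $\rho$, then $|s|\asymp\|\tilde b\|$, and $\zeta$ lies within $O(\rho/\|\tilde b\|)$ of the real line spanned by $d\tilde b$. This gives
$$\meas(\mcZ_\gamma)\ll(\rho/\|\tilde b\|)^{r-1},$$
a bound which holds trivially when $\|\tilde b\|\ll\rho$. By \eqref{entries} we have $\|b\|\ll T/R$. The contribution to \eqref{Mmeas} is therefore
$$\ll\Bigl(\frac{\rho T}{R}\Bigr)^{r-1}\sum_{\substack{0\neq b\in\mcO\\ \|b\|\ll T/R}}\|b\|^{1-r}\ll\rho^{r-1}\Bigl(\frac TR\Bigr)^r=\frac{T^{(2r+1)/3}}{R^r}.$$

\subsection{The case $b=0$, $c\neq0$}
Now $a=j\zeta'/\zeta$ is a unit, bounded at every place, so there are again $O(1)$ choices for $a$ and $d$. Put
$$k=aj=1+a\tilde c\zeta.$$
Then $\Nm k=\Nm j\asymp1$. Since $\zeta'=a\zeta/j$, we have $Z(\zeta')/Z(\zeta)=(\Nm k)^{-1/r}j/a$, and \eqref{conditions} becomes
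$$k=(\Nm k)^{-1/r}+O(\rho).$$
Taking norms gives $\Nm k=(\Nm k)^{-1}+O(\rho)$, and so $\Nm k=1+O(\rho)$. It follows that $k=1+O(\rho)$, which means that $\|\tilde c\|\ll\rho$, or $\|c\|\ll RT^{-4/3}$. By Lemma \ref{lemcount}(a) there are $O(R^rT^{-4r/3})$ such $c$, and each matrix contributes $O(1)$ to \eqref{Mmeas}.

Adding the three cases proves Proposition \ref{propoverlap}.

\end{document}
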